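\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb}
\usepackage[utf8]{inputenc}
\usepackage{enumerate}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{rmk}{Remark}[section]
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\Exp}{\mathrm{e}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\f}{\mathbf{f}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\mU}{\mathcal{U}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}

\begin{document}

\title[Upscale energy transfer in Kolmogorov flow]{Upscale energy transfer in the two-dimensional Kolmogorov flow: lower bounds uniform in the viscosity}
\author{Claude}
\date{Autonomous unpublished manuscript}

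\begin{abstract}
We study the two-dimensional Navier-Stokes equations driven by Kolmogorov's force on a periodic box of aspect ratio $\alpha<1$. We prove that the instability of the laminar flow changes long-time averages by an amount that does not vanish with the viscosity. At small viscosity, a solution either converges to the laminar flow, which happens only for a nowhere dense set of initial data, or has mean dissipation at most $1-c$ times the laminar one. The constant $c>0$ depends only on $\alpha$. If $1/\alpha$ is not an integer, the scales larger than the forcing scale hold a fixed fraction of the energy for most of the time. For the same boxes and a white-in-time force on the same modes, every non-Gaussian ergodic stationary measure sends a fixed fraction of the injected energy to larger scales and a fixed fraction of the injected enstrophy to smaller scales. The results require no hypothesis on the statistics of the solutions.
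\end{abstract}

\subjclass[2020]{35Q30, 37L40, 60H15, 76E30, 76F02}
\keywords{Kolmogorov flow, inverse energy transfer, long-time averages, stationary measures, vanishing viscosity}

\maketitle

\section{Introduction}

Two-dimensional turbulence is expected to carry energy from the forcing scale toward larger scales, and enstrophy toward smaller ones. Since the nonlinearity conserves both quantities, neither transfer can occur without the other \cite{Fjortoft}. Kraichnan's theory \cite{Kraichnan} presupposes that they persist as the viscosity tends to zero. Rigorous versions of this picture, such as \cite{FJMR,BCPW}, are conditional: they assume properties of the solutions that have not been verified. Here we prove unconditional lower bounds on these transfers, uniform in the viscosity, for the model proposed by Kolmogorov \cite{ArnoldMeshalkin}.

The model consists of the Navier-Stokes equations
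\be\label{NSE}
 \frac{\partial\bu}{\partial t}-\nu\Delta\bu+(\bu\cdot\nabla)\bu+\nabla p=\f,\qquad \nabla\cdot\bu=0,
\ee
for velocities with zero mean on the torus $\Omega=(\mathbb R/\frac{2\pi}{\alpha}\mathbb Z)\times(\mathbb R/2\pi\mathbb Z)$, with $\f$ a positive multiple of $(\sin x_2,0)$. For every $\nu>0$ they have the laminar solution $\bu_*=\f/\nu$. If $\alpha\ge1$, then $\bu_*$ attracts all solutions \cite{Yudovich,Marchioro}. If $\alpha<1$, Meshalkin and Sinai \cite{MeshalkinSinai} showed that $\bu_*$ is linearly unstable for small $\nu$, and Yudovich \cite{Yudovich} constructed secondary flows near the threshold. Nonlinear instability theorems (see \cite{FSV} for the inviscid case) show that some solutions leave a neighborhood of $\bu_*$.

These results leave open whether the instability is visible in long-time averages as $\nu\to0$. A solution might leave $\bu_*$, come back much closer, and spend almost all of its time nearby. The secondary flows might also approach $\bu_*$, relative to its size. The usual methods for bounding averages (see, e.g., \cite{CKG}) cannot exclude these scenarios, because they apply to all solutions, while $\bu_*$ has the largest possible dissipation and no energy transfer at all. The difficulty of obtaining bounds that disregard an unstable solution is discussed in \cite{FGHC}.

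We exclude both scenarios. Let $\av{\cdot}$ denote the long-time average, $|\cdot|$ the root mean square over $\Omega$, and $P$ the projection onto the wave vectors of length less than one, that is, onto the scales larger than that of $\f$. For every $\alpha<1$ and all small $\nu$, each solution either converges to $\bu_*$ or satisfies
\be\label{intro1}
 \nu\av{|\nabla\bu|^2}\le(1-c)\,\nu|\nabla\bu_*|^2 ,
\ee
where $c>0$ depends only on $\alpha$. The second alternative holds for an open and dense set of initial data (Proposition \ref{propdich} and Theorem \ref{thmdrag}). When $1/\alpha\notin\bN$, these solutions also satisfy
\be\label{intro2}
 \av{\frac{|\bu|}{|P\bu|}}\le C,\qquad \text{mean energy flux to the large scales}\ \ge\ c\,\nu\av{|\bu|}^2
\ee
(Theorem \ref{thmsteadyflux}).

We then let the same Fourier modes be driven by white noise. The laminar flow is replaced by a Gaussian stationary measure, and Hairer and Mattingly \cite[Section 5]{HairerMattingly} asked whether there are other stationary measures in such degenerate situations. Liu, Liu and Shi \cite{LLS} recently answered this for noise on any single Fourier shell of radius greater than one on the square torus. They showed that a second ergodic measure exists for each small $\nu$, and that the transverse Lyapunov exponent of the Gaussian measure is of order $\nu^{-1/2}$. Theirs is the closest earlier work. Those statements do not say how much energy the second measure carries away from the forced shell. In our setting, with $1/\alpha\notin\bN$, we show that every non-Gaussian ergodic measure has a mean upscale energy flux of at least $c$ times the injection rate, for all small $\nu$ (Theorem \ref{thmnoise}). The same holds for the downscale enstrophy flux. Corollary \ref{corsquare} transfers the results to the square torus.

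Our starting point is the quantity $Y=|\bu|^2-|\nabla\bu|^2$. It is conserved by the nonlinearity and is not affected by the force. Its evolution law was used in \cite{TranShepherd} and \cite{LLS}, and is related to the invariant cones of \cite{CFKM}. Once positive, $Y$ stays positive and can decay only at the viscous rate, and the low modes then control the high ones. The new ingredient is a differential inequality for a Chetaev-type function, which holds on all of $\{Y\ge0\}$, with no smallness assumption. It shows that a small positive $Y$ is amplified within one viscous time unit by a factor as large as we please.

In Section \ref{secPrelim} we fix the notation and collect the identities that we use. Section \ref{secMain} begins with the differential inequality, and then treats the steady force in Subsection \ref{subsecSteady} and the white noise in Subsection \ref{subsecNoise}. The Appendix contains the construction of the unstable modes of the linearized Euler equations.

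\section{Preliminaries}\label{secPrelim}

We refer to \cite{CF,FMRT} for the deterministic theory of \eqref{NSE} and to \cite{KS} for the stochastic one. From now on $\alpha\in(0,1)$ is fixed. The letters $c$ and $C$ denote positive constants that depend only on $\alpha$, unless stated otherwise, and may change from line to line.

We write $(\cdot,\cdot)$ and $|\cdot|$ for the inner product and the norm of $L^2(\Omega)$ with normalized measure. The space $H$ consists of the divergence-free fields in $L^2(\Omega)^2$ with zero mean, and $V=H\cap H^1(\Omega)^2$. Measuring velocity in units of $\nu$ and time in units of $1/\nu$, we may assume that $\nu=1$. The rescaled steady force then has norm $G=|\f|/\nu^2$, the Grashof number.

Let $\omega=\partial_1u_2-\partial_2u_1$ be the vorticity. On scalar functions with zero mean, set
\[
 A=-\Delta,\qquad \bu_\omega=(\partial_2,-\partial_1)A^{-1}\omega,\qquad B(\omega,\theta)=\bu_\omega\cdot\nabla\theta,\qquad L=I-A^{-1}.
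\]
The wave vectors are $k=(\alpha m,n)$, with $(m,n)\in\mathbb Z^2\setminus\{0\}$. We denote by $P$, $\Pi$ and $Q$ the projections onto $|k|<1$, $|k|=1$ and $|k|>1$, respectively. The range $E$ of $\Pi$ contains
\[
 E_0=\operatorname{span}\{\cos x_2,\sin x_2\},
\]
and $E=E_0$ if and only if $1/\alpha\notin\bN$. Let $\zeta_0=-\sqrt2\cos x_2$, so that $|\zeta_0|=1$ and the laminar vorticity is $\omega_*=G\zeta_0$.

Both kinds of force are covered by the equation
\be\label{vort}
 \rd\omega+\big(A\omega+B(\omega,\omega)\big)\rd t=\rd h,
\ee
where $h:[0,\infty)\to E_0$ is continuous. The steady case is $h(t)=t\omega_*$. For $\omega(0)\in L^2$, equation \eqref{vort} has a unique solution in $C([0,\infty);L^2)\cap L^2_{\rm loc}([0,\infty);H^1)$. In the steady case the same regularity holds at positive times for $\bu(0)\in H$.

Write $z=\Pi\omega$ and $w=\omega-z$. Since $A^{-1}z=z$, we have $B(z,z)=0$ and $B(z,w)+B(w,z)=\bu_z\cdot\nabla Lw$. Thus
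\begin{gather}
 w'+Aw+(I-\Pi)\big(\bu_z\cdot\nabla Lw+B(w,w)\big)=0,\label{eqw}\\
 \rd z+\Big(z+\Pi\big(\bu_z\cdot\nabla Lw+B(w,w)\big)\Big)\rd t=\rd h.\label{eqz}
\end{gather}
For smooth $\varphi$, integration by parts gives
\be\label{bil}
 |(B(w,w),\varphi)|\le C\|\nabla\varphi\|_{L^\infty}|w|^2,\qquad
 |(\bu_z\cdot\nabla Lw,\varphi)|\le C\|\nabla\varphi\|_{L^\infty}|z||w|.
\ee
If $1/\alpha\notin\bN$, then $\bu_z\cdot\nabla Lw=(\partial_2z)\,\partial_1Lw$ has zero mean in $x_1$, and so
\be\label{nolinear}
 \Pi(\bu_z\cdot\nabla Lw)=0 .
\ee

Define
\[
 Y=|\bu|^2-|\omega|^2=-(Lw,w),\qquad D=|A^{1/2}Lw|^2 .
\]
The function $Lw=\omega-A^{-1}\omega$ is orthogonal to $E$ and to $B(\omega,\omega)$, and $(Aw,Lw)=D-Y$. Testing \eqref{eqw} with $Lw$, we find that, whatever $h$ is,
\be\label{Yode}
 Y'+2Y=2D .
\ee
Equivalently, for $t\ge s$,
\be\label{Yint}
 Y(t)=\Exp^{-2(t-s)}Y(s)+2\int_s^t\Exp^{-2(t-\tau)}D(\tau)\,\rd\tau .
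\ee
In particular, the set $\{Y>0\}$ is forward invariant. The symbol $1-|k|^{-2}$ of $L$ is bounded away from zero for $|k|\neq1$. Hence
\be\label{YD}
 D\ge c|w|^2,\qquad Y\le|P\bu|^2\le\alpha^{-2}|P\omega|^2\le\alpha^{-2}|w|^2 ,
\ee
and
\be\label{equiv}
 \alpha|\bu|\le|\omega|\le|\bu|\qquad\text{whenever }Y\ge0 .
\ee

The energy flux into the large scales and the enstrophy flux into the small scales are
\[
 \mathfrak e=-(B(\omega,\omega),A^{-1}P\omega),\qquad \mathfrak z=-(B(\omega,\omega),Q\omega).
\]
They satisfy
\be\label{flux}
 \tfrac12(|P\bu|^2)'+|P\omega|^2=\mathfrak e,\qquad \tfrac12(|Q\omega|^2)'+|\nabla Q\omega|^2=\mathfrak z .
\ee
So their means are those of $|P\omega|^2$ and $|\nabla Q\omega|^2$. Since $D-Y=|\nabla\omega|^2-|\omega|^2=\sum_k(|k|^2-1)|\omega_k|^2$, we also have
\be\label{dual}
 |\nabla Q\omega|^2\ge D-Y+c|P\omega|^2 .
\ee

Finally, we need the following description of the hyperbolic modes of the Euler equations linearized at $\zeta_0$. Let $\mathcal I=\{m\in\mathbb Z:0<\alpha m<1\}$, which is finite and nonempty.

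\begin{prop}\label{propmodes}
For each $m\in\mathcal I$ there are $\sigma_m>0$ and smooth complex functions $\varphi_m^\pm$, each of the form $\Exp^{i\alpha mx_1}\phi(x_2)$, with the following properties.
\begin{enumerate}[(i)]
\item For every $w\in L^2$ with zero mean, $(Lw,\bu_{\zeta_0}\cdot\nabla\varphi_m^\pm)=\pm\sigma_m(w,\varphi_m^\pm)$.
\item If $w$ is real, orthogonal to $E$, and $(Lw,w)\le0$, then
\[
 |w|^2\le C\sum_{m\in\mathcal I}\big(|(w,\varphi_m^+)|^2+|(w,\varphi_m^-)|^2\big).
\]
\end{enumerate}
\end{prop}

The ideas behind this proposition are known. The modes come from the continued fractions of \cite{MeshalkinSinai,FSV}, and (ii) is an instance of the index theory of \cite{LinZeng}; see also \cite[Theorem 3.1]{LLS}. A direct proof is given in the Appendix.

\section{Main Results}\label{secMain}

We first explain the mechanism. Suppose that $Y$ is positive but much smaller than $|\bu|^2$. If $w$ is also small, then $\omega$ is close to a strong shear flow. By Proposition \ref{propmodes}, the size of $w$ is comparable to that of its stable and unstable components, so $w$ cannot stay at the level $\sqrt Y$ for longer than a few turnover times. Therefore $D$ is on average much larger than $Y$, and \eqref{Yode} makes $Y$ grow. An excursion may well bring $w$ back close to zero, but by \eqref{Yint} it cannot undo this growth.

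The next proposition expresses this in a form that does not require following the excursions.

\begin{prop}\label{propM}
Let $\omega$ be a solution of \eqref{vort} with $Y\ge0$ on an interval $J$, and let $\zeta:J\to E_0$ be absolutely continuous. Then there is an absolutely continuous function $M:J\to\mathbb R$ such that $|M|\le C|\zeta||w|$ and, almost everywhere,
\be\label{ineqM}
 M'\ge c|\zeta|^2|w|-C\big(|\zeta||z-\zeta|+|\zeta|+|\zeta||w|+|\zeta'|\big)|w| .
\ee
\end{prop}

\begin{proof}
Every $\zeta\in E_0$ can be written as $|\zeta|\,\zeta_0(x_2-\vartheta)$. Put
\[
 \Phi_m^\pm(\zeta)=|\zeta|\,\varphi_m^\pm(x_1,x_2-\vartheta).
\]
These maps are homogeneous of degree one and smooth away from $\zeta=0$, hence Lipschitz from $E_0$ to $C^2(\Omega)$. Their values are orthogonal to $E$. Let
\[
 \ell_m^\pm(t)=\big(w(t),\Phi_m^\pm(\zeta(t))\big).
\]
By Proposition \ref{propmodes}(i) and translation invariance,
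\[
 -(\bu_\zeta\cdot\nabla Lw,\Phi_m^\pm)=\pm\sigma_m|\zeta|\,\ell_m^\pm .
\]
Testing \eqref{eqw} with $\Phi_m^\pm$, we obtain $(\ell_m^\pm)'=\pm\sigma_m|\zeta|\ell_m^\pm+R_m^\pm$, where
\[
 R_m^\pm=-(w,A\Phi_m^\pm)-(\bu_{z-\zeta}\cdot\nabla Lw,\Phi_m^\pm)-(B(w,w),\Phi_m^\pm)+\big(w,\tfrac{\rd}{\rd t}\Phi_m^\pm\big).
\]
By \eqref{bil},
\[
 |R_m^\pm|\le R:=C\big(|\zeta|+|\zeta||z-\zeta|+|\zeta||w|+|\zeta'|\big)|w| .
\]
Let $\|\ell^\pm\|$ be the Euclidean norm of $(\ell_m^\pm)_{m\in\mathcal I}$, and let $\sigma=\min_m\sigma_m$. Then, almost everywhere,
\[
 \|\ell^+\|'\ge\sigma|\zeta|\|\ell^+\|-CR,\qquad \|\ell^-\|'\le-\sigma|\zeta|\|\ell^-\|+CR .
\]
Since $Y\ge0$, Proposition \ref{propmodes}(ii), applied to a translate of $w$, gives $\|\ell^+\|+\|\ell^-\|\ge c|\zeta||w|$. Thus $M=\|\ell^+\|-\|\ell^-\|$ has the stated properties.
\end{proof}

When $E=E_0$, we can let $\zeta$ follow $z$.

\begin{cor}\label{corM}
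Assume that $1/\alpha\notin\bN$. Let $\omega$ be a solution of \eqref{vort} with $Y\ge0$ on $J$. Suppose that $h=g+h_1$ on $J$, where $g,h_1$ take values in $E_0$ and $h_1$ is absolutely continuous. Then there is an absolutely continuous function $M$ such that $|M|\le C(|\omega|+|g|)|w|$ and
\be\label{ineqM2}
 M'\ge c|\omega|^2|w|-C|\omega||w|^2-C\big(|g|^2+|h_1'|+1\big)|w| .
\ee
\end{cor}

\begin{proof}
Take $\zeta=z-g$. By \eqref{eqz} and \eqref{nolinear}, $\zeta'=h_1'-z-\Pi B(w,w)$, and so $|\zeta'|\le|h_1'|+|\omega|+C|w|^2$. Moreover,
\[
 |\zeta|\le|\omega|+|g|,\qquad |\zeta|^2\ge\tfrac12|\omega|^2-\tfrac12|w|^2-|g|^2,\qquad |w|\le|\omega| .
\]
Inserting these bounds in \eqref{ineqM} yields
\[
 M'\ge c|\omega|^2|w|-C|\omega||w|^2-C\big(|\omega||g|+|g|^2+|\omega|+|g|+|h_1'|\big)|w| .
\]
Young's inequality gives \eqref{ineqM2}.
\end{proof}

The following lemma converts such inequalities into growth of $Y$.

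\begin{lem}\label{lemgain}
Given $T,\ell,K>0$ and $\Lambda>1$, there are $\eta,b_0>0$, depending only on these numbers and on $\alpha$, with the following property. Let $\omega$ be a solution of \eqref{vort} on $[t,t+T]$, let $J\subset[t,t+T]$ be an interval of length $\ell$, and let $b\ge b_0$. Suppose that $\chi:J\to[0,1]$ is measurable with $\int_J\chi\ge\ell/2$, and that $N$ is absolutely continuous on $J$, with
\be\label{hypgain}
 |N|\le K|w|,\qquad b\,\chi\,|w|\le N'+K\big(|w|+|w|^2\big).
\ee
If $0<Y(t)\le\eta b^2$, then $Y(t+T)\ge\Lambda Y(t)$.
\end{lem}

\begin{proof}
In this proof the constants may depend on $T$, $\ell$ and $K$. Let $\phi:J\to[0,1]$ vanish at the endpoints, equal $1$ outside the two end intervals of length $\ell/8$, and satisfy $|\phi'|\le8/\ell$. Then $\int_J\phi\chi\ge\ell/4$. Put $S=\int_J|w|^2$. Multiplying \eqref{hypgain} by $\phi$ and integrating by parts, we obtain
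\[
 b\int_J\phi\chi|w|\le C\big(\sqrt S+S\big).
\]
By \eqref{Yint} and \eqref{YD}, we have $|w|\ge\alpha\Exp^{-T}\sqrt{Y(t)}$ on $J$, and $S\le CY(t+T)$. Hence
\[
 b\sqrt{Y(t)}\le C_1\Big(\sqrt{Y(t+T)}+Y(t+T)\Big).
\]
If $Y(t+T)<\Lambda Y(t)$, it follows that $b\le C_1\sqrt\Lambda+C_1\Lambda\sqrt\eta\,b$. This is impossible when $C_1\Lambda\sqrt\eta\le1/2$ and $b_0>2C_1\sqrt\Lambda$.
\end{proof}

\subsection{The case of a steady force}\label{subsecSteady}

Let $h(t)=t\omega_*$. The energy equation reads
\be\label{energy}
 \tfrac12(|\bu|^2)'+|\omega|^2=(\omega_*,\omega).
\ee
By the Poincar\'e inequality, every solution satisfies
\be\label{absorb}
 |\bu(t)|\le2\alpha^{-2}G\qquad\text{for all large }t .
\ee
We define $\av\varphi=\operatorname{LIM}_{T\to\infty}T^{-1}\int_{t_1}^T\varphi\,\rd t$, where LIM is any generalized limit \cite{FMRT} and $t_1$ is large. The value does not depend on $t_1$. The bounds below hold for every choice of LIM, and therefore also for upper and lower limits. Set
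\[
 \mU=\{\bu(0)\in H:\ Y(t)>0\text{ for some }t>0\}.
\]

\begin{prop}\label{propdich}
If $\bu(0)\notin\mU$, then $|\omega(t)-\omega_*|\to0$ as $t\to\infty$. The set $\mU$ is open in $H$, and it is dense if $G$ is large enough.
\end{prop}

\begin{proof}
Suppose that $Y\le0$ for all $t>0$. By \eqref{Yint}, $Y(t)\to0$ and $\int_1^\infty D\,\rd t<\infty$. Thus $|\omega|^2=|\bu|^2-Y$ is bounded for $t\ge1$. Consequently $P\omega$ is Lipschitz in time. It is also square integrable, by \eqref{YD}, so it tends to zero. Since $c|Q\omega|^2\le-Y+C|P\omega|^2$, we obtain $|w|\to0$. Then \eqref{eqz} and \eqref{bil} give $z\to\omega_*$.

The set $\mU$ is open because the solution operator is continuous from $H$ to $V$ at positive times.

To prove density, let $\mathcal S:H\to H$ be the time-one map. It is of class $C^1$, and $\mathcal T=\mathcal S'(\bu_*)$ is compact. By the theorem of Meshalkin and Sinai \cite{MeshalkinSinai}, for $\alpha<1$ and large $G$ the linearization of \eqref{NSE} at $\bu_*$ has an eigenvalue with positive real part. Hence $H=H_u\oplus H_c$, where $H_u\ne\{0\}$ is the spectral subspace of $\mathcal T$ for the eigenvalues of modulus greater than one and $H_c$ is its invariant complement. There are $\kappa>0$ and an equivalent norm $\|d\|=\max\{\|d_u\|,\|d_c\|\}$ such that
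\[
 \|\mathcal Td_u\|\ge(1+4\kappa)\|d_u\|,\qquad \|\mathcal Td_c\|\le(1+\kappa)\|d_c\| .
\]
Let $\mathcal B$ be a closed ball centered at $\bu_*$ on which $\|\mathcal S'-\mathcal T\|\le\kappa$. If the difference of two points of $\mathcal B$ lies in the cone $\{\|d_c\|\le\|d_u\|\}$, then so does the difference of their images, and its norm is multiplied by at least $1+3\kappa$. Therefore two orbits that remain in $\mathcal B$ cannot differ by a nonzero element of this cone.

By the first part of the proof, $H\setminus\mU$ is covered by the closed sets
\[
 \Sigma_n=\{\bu_0:\mathcal S^j\bu_0\in\mathcal B\text{ for all }j\ge n\}.
\]
Suppose that $\Sigma_n$ has an interior point $\bu_0$, which we may take in $V$. The operator $(\mathcal S^n)'(\bu_0)$ has dense range, because the adjoint linearized equation has the backward uniqueness property \cite{BardosTartar}. It therefore maps some $\mathbf v\in H$ into the interior of the cone. For small $s>0$, the points $\mathcal S^n\bu_0$ and $\mathcal S^n(\bu_0+s\mathbf v)$ contradict the previous paragraph. So each $\Sigma_n$ is nowhere dense, and $\mU$ is dense by Baire's theorem.
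\end{proof}

We can now prove \eqref{intro1}.

\begin{thm}\label{thmdrag}
For every $\alpha\in(0,1)$ there are $c,G_0>0$ such that, if $G\ge G_0$ and $\bu(0)\in\mU$, then
\[
 \av{|\omega-\omega_*|^2}\ge cG^2\qquad\text{and}\qquad\av{|\omega|^2}\le(1-c)G^2 .
\]
\end{thm}

\begin{proof}
We consider only times so large that $Y>0$ and \eqref{absorb} holds. By \eqref{equiv}, $|\omega|\le CG$ at these times. Proposition \ref{propM} with $\zeta\equiv\omega_*$ gives $|M|\le CG|w|$ and
\[
 M'\ge c_1G^2|w|-C_1G\big(|z-\omega_*|+1+|w|\big)|w| .
\]
Let $\delta=c_1/(2C_1)$ and $\chi=\chi_0(|z-\omega_*|/(\delta G))$, where $\chi_0:[0,\infty)\to[0,1]$ is Lipschitz, equals $1$ on $[0,1/2]$ and vanishes on $[1,\infty)$. By \eqref{eqz} and \eqref{bil}, $|z'|\le CG(1+|w|)$, and so $|\chi'|\le C(1+|w|)$. Therefore
\[
 (\chi M)'\ge\tfrac12c_1G^2\chi|w|-CG\big(|w|+|w|^2\big).
\]
Thus $N=2\chi M/(c_1G)$ satisfies \eqref{hypgain} with $b=G$ and a constant $K$ depending only on $\alpha$.

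Let $\eta$ and $b_0$ be given by Lemma \ref{lemgain} for this $K$, for $T=\ell=1$ and for $\Lambda=\Exp^4$, and assume $G\ge b_0$. Set
\[
 \eta_1=\min\{\delta^2/8,\ \alpha^2\Exp^{-2}\eta\}.
\]
Call the interval $[n,n+1]$ \emph{quiet} if $\int_n^{n+1}|\omega-\omega_*|^2\rd t\le\eta_1G^2$. On a quiet interval, Chebyshev's inequality shows that $\chi=1$ outside a set of measure at most $1/2$. Also, by \eqref{Yint} and \eqref{YD},
\[
 |\omega-\omega_*|^2\ge|w|^2\ge\alpha^2\Exp^{-2}Y(n)\qquad\text{on }[n,n+1],
\]
so that $Y(n)\le\eta G^2$. Lemma \ref{lemgain} then gives $Y(n+1)\ge\Exp^4Y(n)$. On any other interval, $Y(n+1)\ge\Exp^{-2}Y(n)$.

Since $Y$ is bounded above, the quiet intervals have upper density at most $1/3$. Hence $\av{|\omega-\omega_*|^2}\ge\frac23\eta_1G^2$. Finally, \eqref{energy} can be rewritten as
\[
 |\omega-\omega_*|^2=G^2-|\omega|^2-(|\bu|^2)' ,
\]
and averaging gives the second inequality.
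\end{proof}

Proposition \ref{propdich}, Theorem \ref{thmdrag} and Birkhoff's theorem show that the laminar value of the dissipation is isolated.

\begin{cor}\label{corgap}
If $G\ge G_0$, every ergodic invariant probability measure $\mu$ other than the Dirac mass at $\bu_*$ satisfies $\int|\omega|^2\rd\mu\le(1-c)G^2$. This applies in particular to all other steady states and to all periodic orbits.
\end{cor}

The next theorem locates the energy and proves \eqref{intro2}.

\begin{thm}\label{thmsteadyflux}
Assume that $1/\alpha\notin\bN$. There are $c,C,G_0>0$ such that, if $G\ge G_0$ and $\bu(0)\in\mU$, then
\be\label{fraction}
 \av{\frac{|\bu|}{|P\bu|}}\le C
\ee
and
\be\label{steadyflux}
 \av{\mathfrak e}\ge c\av{|\bu|}^2,\qquad\av{\mathfrak z}\ge c\av{|\bu|}^2 .
\ee
In particular, for every $s>0$, the fraction of time during which $|P\bu|<s|\bu|$ is at most $Cs$.
\end{thm}

\begin{proof}
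Again we consider only large times, and we assume $G\ge1$. Corollary \ref{corM} with $g=0$ gives $|M|\le C|\omega||w|$ and
\be\label{Msteady}
 M'\ge c|\omega|^2|w|-C|\omega||w|^2-CG|w| .
\ee

\emph{Step 1: $Y\ge cG$ for all large times.} Fix $T>1$ with $(2\alpha^{-2}+1)\Exp^{1-T}\le1/4$. Suppose that $Y(t+T)\le\eta_2G$, where $\eta_2>0$ is to be chosen. By \eqref{Yint} and \eqref{YD}, $\int_t^{t+T}|w|^2\le C\eta_2G$. By \eqref{eqz} and \eqref{nolinear},
\[
 (z-\omega_*)'+(z-\omega_*)=-\Pi B(w,w).
\]
Hence, on $J=[t+T-1,t+T]$,
\[
 |z-\omega_*|\le G/4+C\eta_2G\le G/2 ,
\]
provided that $\eta_2$ is small. Thus $G/2\le|\omega|\le CG$ on $J$. By \eqref{Msteady}, a constant multiple of $M/G$ satisfies \eqref{hypgain} with $b=G$ and $\chi=1$. Moreover, $Y(t)\le\Exp^{2T}\eta_2G$, which is at most $\eta G^2$ when $G$ is large. Lemma \ref{lemgain} with $\Lambda=2$ gives $Y(t+T)\ge2Y(t)$.

We have shown that $Y(t+T)\ge\min\{2Y(t),\eta_2G\}$ for all large $t$. Iterating, and using \eqref{Yint} at the intermediate times, we obtain the claim.

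\emph{Step 2: an inequality at variable amplitude.} Let $b(t)=(|\bu|^2+G)^{1/2}$ and $N=M/b$. Then $|N|\le C|w|$, and $|b'|\le G+b$ by \eqref{energy} and \eqref{equiv}. Since $|\omega|^2\ge\alpha^2(b^2-G)$ and $b\ge\sqrt G$, dividing \eqref{Msteady} by $b$ gives
\[
 c\,b|w|\le N'+C|w|^2+C\sqrt G\,|w|\le N'+C\big(|w|^2+G\big).
\]
By \eqref{YD} and Step 1, it follows that
\be\label{key}
 c\,b\sqrt Y\le N'+C(D+Y).
\ee

\emph{Step 3: averaging.} For large times $N$, $Y$ and $\log Y$ are bounded. So \eqref{Yode} gives
\be\label{balances}
 \av D=\av Y,\qquad\av{D/Y}=1 .
\ee
Averaging \eqref{key}, we obtain
\be\label{av1}
 \av{b\sqrt Y}\le C\av Y .
\ee
Next we divide \eqref{key} by $Y$. By \eqref{absorb} and Step 1, $|N|/Y\le C$. Also $|Y'|/Y\le2+2D/Y$. Therefore
\[
 c\,\frac b{\sqrt Y}\le\Big(\frac NY\Big)'+\frac{|N|}Y\frac{|Y'|}Y+C\Big(\frac DY+1\Big)\le\Big(\frac NY\Big)'+C\Big(\frac DY+1\Big),
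\]
and \eqref{balances} gives
\be\label{av2}
 \av{b/\sqrt Y}\le C .
\ee
Since $|\bu|\le b$ and $Y\le|P\bu|^2$, this proves \eqref{fraction}. By the Cauchy-Schwarz inequality, \eqref{av1} and \eqref{av2},
\[
 \av{|\bu|}^2\le\av{b/\sqrt Y}\av{b\sqrt Y}\le C\av Y\le C\av{|P\omega|^2}.
\]
Now \eqref{steadyflux} follows from \eqref{flux}, \eqref{dual} and \eqref{balances}.
\end{proof}

\begin{rmk}\label{rmkintermittent}
The mean injection rate of energy is $\av{|\omega|^2}\le\av{|\bu|^2}$. Hence the fraction of the injected energy that goes to the large scales is at least $c\av{|\bu|}^2/\av{|\bu|^2}$. This is a fixed fraction for steady states and traveling waves, and for any family of solutions on which $\av{|\bu|^2}/\av{|\bu|}^2$ stays bounded. We do not prove that this ratio is always bounded. No such factor appears for white noise.
\end{rmk}

\subsection{The case of a white-in-time force}\label{subsecNoise}

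Throughout this subsection $1/\alpha\notin\bN$. We take $h=\Gamma W$, where
\[
 W=\sqrt2\,(a_1\beta_1\cos x_2+a_2\beta_2\sin x_2),\qquad a_1^2+a_2^2=1,
\]
and $\beta_1,\beta_2$ are independent standard Brownian motions. One of the $a_j$ may vanish, and the constants do not depend on them. If $\varepsilon$ is the energy injection rate in the original units, then $\Gamma^2=2\varepsilon/\nu^3$.

Equation \eqref{vort} defines a Feller process on $L^2$. Every stationary measure satisfies
\be\label{statbal}
 \int|\omega|^2\rd\mu=\int|\nabla\omega|^2\rd\mu=\Gamma^2/2
\ee
and has finite moments of $|\omega|$ of all orders \cite{KS}. The number $\Gamma^2/2$ is the injection rate of both energy and enstrophy. On $E$ the dynamics is an Ornstein-Uhlenbeck process, whose only stationary measure is Gaussian. Every other ergodic stationary measure has $\mu(E)=0$.

For $\theta>0$, define
\[
 \Psi=(\Gamma^2/Y)^\theta\ \text{ if }Y>0,\qquad\Psi=+\infty\ \text{ if }Y\le0 .
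\]
The use of such a negative power is standard in the theory of stochastic persistence \cite{Benaim}. The point of the next proposition is that its constants do not depend on $\Gamma$.

\begin{prop}\label{propdrift}
There are $\theta,\kappa\in(0,1)$ and $C,\Gamma_0>0$, depending only on $\alpha$, such that, for $\Gamma\ge\Gamma_0$ and every deterministic initial datum with $Y(0)>0$,
\be\label{drift}
 \bE\,\Psi(\omega(2))\le\kappa\,\Psi(\omega(0))+C .
\ee
\end{prop}

\begin{proof}
Let $\mathcal E=|\bu|^2$ and $b=(\mathcal E(0)+\Gamma^2)^{1/2}$, and assume $\Gamma\ge1$. By It\^o's formula,
\[
 \rd\mathcal E=(\Gamma^2-2|\omega|^2)\,\rd t+2\Gamma(z,\rd W),
\]
where $|z|^2\le|\omega|^2\le\mathcal E$ by \eqref{equiv}. Hence $\bE\,\mathcal E(1)\ge\Exp^{-2}b^2$. For $J=[1,1+\ell]$, with $\ell\le1$, put $g(t)=\Gamma(W(t)-W(1))$. The Burkholder-Davis-Gundy inequality gives
\[
 \bE\sup_{[0,2]}\mathcal E^2\le Cb^4,\qquad\bE\sup_J|\mathcal E-\mathcal E(1)|\le Cb^2\sqrt\ell,\qquad\bE\sup_J|g|\le Cb\sqrt\ell .
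\]
By the Paley-Zygmund inequality, $\mathcal E(1)\ge b^2/15$ with probability at least $4p$, where $p>0$ is an absolute constant.

Let $\delta>0$. By Chebyshev's inequality, we can choose an absolute constant $K_0$, and $\ell$ depending only on $\delta$, so that the event
\[
 \mathcal G=\big\{b^2/30\le\mathcal E\le K_0b^2\ \text{ and }\ |g|\le\delta b\ \text{ on }J\big\}
\]
has probability at least $p$. On $\mathcal G$ we apply Corollary \ref{corM}, path by path, with this $g$ and with $h_1=\Gamma W(1)$ constant. Since $|\omega|^2\ge\alpha^2b^2/30$ on $J$, we can fix $\delta$, depending only on $\alpha$, so that the term containing $|g|^2$ in \eqref{ineqM2} is absorbed. We obtain
\[
 M'\ge cb^2|w|-Cb|w|^2-C|w|,\qquad|M|\le Cb|w|\qquad\text{on }J .
\]
A constant multiple of $M/b$ therefore satisfies \eqref{hypgain} with $\chi=1$.

Choose $\theta\in(0,1)$ with $(1-p)\Exp^{4\theta}\le1-p/2$, and then $\Lambda$ with $\Lambda^{-\theta}\le p/4$. Let $\eta$ and $b_0$ be given by Lemma \ref{lemgain} with $T=2$, and let $\Gamma\ge b_0$. If $Y(0)\le\eta\Gamma^2$, then $Y(2)\ge\Lambda Y(0)$ on $\mathcal G$. In all cases $Y(2)\ge\Exp^{-4}Y(0)$. Hence, if $Y(0)\le\eta\Gamma^2$,
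\[
 \bE\,\Psi(\omega(2))\le\big(\Lambda^{-\theta}+(1-p)\Exp^{4\theta}\big)\Psi(\omega(0))\le(1-p/4)\,\Psi(\omega(0)).
\]
If $Y(0)>\eta\Gamma^2$, then $\Psi(\omega(2))\le\Exp^{4\theta}\eta^{-\theta}$. Together these bounds give \eqref{drift}.
\end{proof}

\begin{thm}\label{thmnoise}
Assume that $1/\alpha\notin\bN$. There are $c,C,\theta,\Gamma_0>0$, depending only on $\alpha$, such that the following hold for $\Gamma\ge\Gamma_0$.
\begin{enumerate}[(i)]
\item There is a stationary measure $\mu$ with $\mu(E)=0$.
\item Every such measure satisfies
\be\label{smallball}
 \mu\{|P\bu|\le s\Gamma\}\le Cs^{2\theta}\qquad\text{for all }s>0,
\ee
and
\be\label{noiseflux}
 \int\mathfrak e\,\rd\mu\ge c\,\Gamma^2,\qquad\int\mathfrak z\,\rd\mu\ge c\,\Gamma^2 .
\ee
\end{enumerate}
In the original units, both mean fluxes are at least $c\,\varepsilon$ for all sufficiently small $\nu$.
\end{thm}

\begin{proof}
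By \eqref{drift} and the Markov property, if $Y(0)>0$, then
\be\label{iterate}
 \bE\,\Psi(\omega(2n))\le\kappa^n\Psi(\omega(0))+C_2,\qquad n\in\bN .
\ee
Also $\Psi(\omega(t+s))\le\Exp^{2\theta s}\Psi(\omega(t))$, by \eqref{Yint}. So $\bE\,\Psi(\omega(t))$ is bounded in $t$. By the enstrophy balance, the time averages of the laws of $\omega(t)$ are tight in $L^2$, and any limit point $\mu$ is stationary. Since $\Psi$ is lower semicontinuous on $L^2$, we have $\int\Psi\,\rd\mu<\infty$. As $\Psi=+\infty$ on $E$, this proves (i).

Now let $\mu$ be any stationary measure with $\mu(E)=0$. We first check, as in \cite[Theorem 2.1]{LLS}, that $Y>0$ almost surely. For $a>0$, stationarity and \eqref{Yint} give
\[
 \mu\{Y<-a\}\le\mu\{Y<-a\Exp^{2t}\},
\]
and the right-hand side tends to zero as $t\to\infty$. So $Y\ge0$ almost surely. If $Y(0)\ge0$ and $Y(1)=0$, then $D=0$ almost everywhere on $[0,1]$, and hence $\omega(1)\in E$. This event has probability zero.

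By stationarity, \eqref{iterate} and Jensen's inequality, for every $R>0$,
\[
 \int\min\{\Psi,R\}\,\rd\mu\le\int\min\{\kappa^n\Psi+C_2,R\}\,\rd\mu .
\]
Letting $n\to\infty$ and then $R\to\infty$, we obtain $\int\Psi\,\rd\mu\le C_2$. Since $Y\le|P\bu|^2$, Chebyshev's inequality gives \eqref{smallball}. It follows that
\[
 \int|P\omega|^2\rd\mu\ge\alpha^2\int|P\bu|^2\rd\mu\ge c\,\Gamma^2 .
\]
By \eqref{statbal}, $\int(D-Y)\,\rd\mu=0$. Thus \eqref{noiseflux} follows from \eqref{flux} and \eqref{dual}.
\end{proof}

Part (i) is the analogue, for our boxes, of \cite[Theorem A(ii)]{LLS}. The new content is the uniformity in (ii). In particular, the laws of $\omega/\Gamma$ under these measures, which are tight by \eqref{statbal}, have no limit point as $\nu\to0$ that charges $E$. The non-uniqueness therefore survives in the inviscid limit.

\begin{cor}\label{corsquare}
Consider \eqref{NSE} on the square torus $(\mathbb R/2\pi\mathbb Z)^2$, forced at the wave vectors $\pm(0,R)$, where $R\in\bN$. The following hold for small $\nu$, with $c>0$ depending only on $R$.
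\begin{enumerate}[(i)]
\item If $R\ge2$ and $\f$ is a positive multiple of $(\sin Rx_2,0)$, then every solution that is $2\pi/R$-periodic in $x_2$ either converges to the laminar flow or satisfies \eqref{intro1}.
\item If $R\ge3$ and the force is white in time, then there is a stationary measure whose mean energy flux into $\{|k|<R\}$ is at least $c\,\varepsilon$.
\end{enumerate}
\end{cor}

\begin{proof}
For $1\le m<R$, the fields with wave vectors in $m\mathbb Z\times R\mathbb Z$ form an invariant subspace. Dilating space by the factor $R$ identifies it with the phase space on $\Omega$, with $\alpha=m/R$. For (i), take $m=1$ and apply Proposition \ref{propdich} and Theorem \ref{thmdrag}. For (ii), take $m=R-1$, so that $1/\alpha=R/(R-1)\notin\bN$, and apply Theorem \ref{thmnoise}.
\end{proof}

\begin{rmk}
Our bounds concern the transfer out of the forced shell. They do not establish an inertial range or any spectral law, and their constants depend on $\alpha$. The restriction $\alpha<1$ is necessary, since otherwise there are no scales larger than that of the force. The restriction $1/\alpha\notin\bN$ in Theorems \ref{thmsteadyflux} and \ref{thmnoise} ensures that every element of $E$ is a shear flow in the direction of the force. We do not know whether it can be removed.
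\end{rmk}

\appendix
\section*{Appendix}
\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}

Here we prove Proposition \ref{propmodes}. Let
\[
 \mathcal L=-\bu_{\zeta_0}\cdot\nabla L=-\sqrt2\,\sin x_2\,\partial_1L,\qquad[\xi,\eta]=(L\xi,\eta).
\]
Since $\bu_{\zeta_0}\cdot\nabla$ is skew-symmetric,
\be\label{skew}
 [\mathcal L\xi,\eta]=-[\xi,\mathcal L\eta].
\ee
Fix $m\in\mathcal I$ and put $\beta=\alpha m$. For $\xi=\Exp^{i\beta x_1}\sum_n\xi_n\Exp^{inx_2}$, we have $(L\xi)_n=\rho_n\xi_n$, where
\[
 \rho_n=1-\frac1{\beta^2+n^2},\qquad\rho_0<0<\rho_1\le\rho_n<1\quad(n\ne0).
\]
Writing $q_n=\rho_n\xi_n$, the equation $\mathcal L\xi=\sigma\xi$ becomes
\be\label{rec}
 \frac\kappa{\rho_n}\,q_n=q_{n+1}-q_{n-1},\qquad\kappa=\frac{\sqrt2\,\sigma}\beta .
\ee

\emph{Construction of the eigenfunctions.} For $\kappa>0$ and $n\ge1$, let $a_n=\kappa/\rho_n\in(\kappa,\kappa/\rho_1]$ and
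\[
 r_n=\cfrac1{a_n+\cfrac1{a_{n+1}+\cdots}}\,,\qquad\text{so that}\qquad r_n(a_n+r_{n+1})=1 .
\]
These continued fractions converge because $\sum a_n=\infty$. They are continuous in $\kappa$, being both increasing and decreasing limits of their convergents.

The value $r_1$ decreases with $a_1,a_3,\dots$ and increases with $a_2,a_4,\dots$. Comparing it with the periodic fraction with entries $\kappa/\rho_1,\kappa,\kappa/\rho_1,\dots$, we find that $r_1\ge r$, where $r>0$ solves $r(\kappa+r)=\rho_1$. Hence $\liminf_{\kappa\to0}r_1\ge\sqrt{\rho_1}$. On the other hand, $r_1<1/\kappa$. By the intermediate value theorem, there is $\kappa>0$ such that
\be\label{disp}
 \kappa=2|\rho_0|\,r_1 .
\ee
Fix this $\kappa$, let $\sigma_m=\beta\kappa/\sqrt2$, and define
\[
 q_0=1,\qquad q_{-n}=r_1\cdots r_n,\qquad q_n=(-1)^nr_1\cdots r_n\qquad(n\ge1).
\]
Then \eqref{rec} holds for $n\ne0$ by the definition of $r_n$, and for $n=0$ by \eqref{disp}. Moreover, $r_n\ge r_*:=(\kappa/\rho_1+1/\kappa)^{-1}$, and so $r_nr_{n+1}=1-a_nr_n\le1-\kappa r_*$. Thus $q_n$ decays exponentially.

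Let $e^+$ be the smooth function with real coefficients $e_n=q_n/\rho_n$, and let $e^-$ have coefficients $(-1)^ne_n$. Then $\mathcal Le^\pm=\pm\sigma_me^\pm$. We set $\varphi_m^\pm=Le^\mp$. By \eqref{skew}, for smooth $w$,
\[
 (Lw,\bu_{\zeta_0}\cdot\nabla\varphi_m^\pm)=[\mathcal Lw,e^\mp]=\pm\sigma_m[w,e^\mp]=\pm\sigma_m(w,\varphi_m^\pm).
\]
This proves (i), by density.

\emph{Coercivity.} By \eqref{skew}, $[e^+,e^+]=0$. Hence $v=\frac12(e^++e^-)$, which keeps only the even coefficients of $e^+$, satisfies
\[
 [v,v]=-\sum_{n\text{ odd}}\rho_ne_n^2<0 .
\]
In other words,
\[
 \tau:=\frac{\sum_{n\ne0}\rho_nv_n^2}{|\rho_0|v_0^2}<1 .
\]
For $\xi=\Exp^{i\beta x_1}\sum_n\xi_n\Exp^{inx_2}$, put $X^2=\sum_{n\ne0}\rho_n|\xi_n|^2$. Solving the identity $[\xi,v]=\sum_n\rho_n\xi_nv_n$ for $\xi_0$ and using the Cauchy-Schwarz inequality, we obtain
\[
 |\rho_0|^{1/2}|\xi_0|\le\sqrt\tau\,X+C|[\xi,v]| .
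\]
Since $[\xi,\xi]=X^2-|\rho_0||\xi_0|^2$ and $\tau<1$, it follows that
\be\label{coer}
 [\xi,\xi]\ge c|\xi|^2-C\big(|(\xi,\varphi_m^+)|^2+|(\xi,\varphi_m^-)|^2\big).
\ee

Now let $w$ be real and orthogonal to $E$, and decompose it according to the wave number $\alpha m$ in $x_1$. For $m\in\mathcal I$, the component with index $m$ satisfies \eqref{coer}, and the one with index $-m$ is its complex conjugate. All the remaining components contain only wave vectors with $|k|>1$, on which $L\ge c$. Summing, we obtain
\[
 (Lw,w)\ge c|w|^2-C\sum_{m\in\mathcal I}\big(|(w,\varphi_m^+)|^2+|(w,\varphi_m^-)|^2\big),
\]
which proves (ii). \qed

\end{document}
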